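# Sublinear Bohnenblust–Hille constants on the Boolean cube

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Bohnenblust–Hille constant for functions of degree $d$ on the Boolean cube is at most $d^{1-1/e+o(1)}=O(d^{0.633})$. The best previous bound was $O(d^{5/2}\log^3 d)$. For $d$-linear forms we prove the bound $d^{o(1)}$.

## 1. Introduction

Put $p_r=2r/(r+1)$. Let $\mathrm{BH}_d$ be the least constant such that
$$\Big(\sum_S|\hat f(S)|^{p_d}\Big)^{1/p_d}\le \mathrm{BH}_d\,\|f\|_\infty$$
for every $n$ and every $f:\{\pm1\}^n\to\mathbb R$ of degree at most $d$. Blei [Bl] proved that $\mathrm{BH}_d$ is finite. The known quantitative bounds are:

| Authors | Bound on $\mathrm{BH}_d$ |
|---|---|
| Defant, Mastyło, Pérez [DMP] | $C^{\sqrt{d\log d}}$ |
| Ivanisvili [I], adapting Pellegrino and Teixeira [PT] | $Cd^{27}$ |
| Slote, Tseng, Volberg [STV] | $Cd^{2.943}$ |
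| Barbosa, Núñez-Alarcón, Pellegrino, Raposo [BNPR] | $Cd^{5/2}(1+\log d)^3$ |

For the special case of $d$-linear forms, the best bounds we know are those of Bayart, Pellegrino and Seoane-Sepúlveda [BPS]: $O(d^{0.365})$ for real scalars and $O(d^{0.212})$ for complex scalars.

**Theorem A.** *For every $\varepsilon>0$ there is $C_\varepsilon$ such that $\mathrm{BH}_d\le C_\varepsilon\, d^{\,1-1/e+\varepsilon}$ for all $d$.*

**Theorem B.** *For every $\varepsilon>0$ there is $C_\varepsilon$ such that every real or complex $d$-linear form $B$ on $(\ell_\infty^n)^d$ satisfies*
$$\Big(\sum_{i_1,\dots,i_d}|B(e_{i_1},\dots,e_{i_d})|^{p_d}\Big)^{1/p_d}\le C_\varepsilon\, d^{\varepsilon}\,\|B\|.$$

The constants $C_\varepsilon$ are very large, and we do not claim that $1-1/e$ is optimal.

**Method and credit.** The standard approach combines mixed-norm inequalities with hypercontractivity [BPS, DMP]. Its recent versions use random colourings of the variables [PT, I, STV, BNPR]. Dividing the degree by $M$ in this way costs a power of $M$. Section 4 is a version of this argument, written with codes and random restrictions, in the spirit of work on Fourier entropy [KKLMS].

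The main new ingredient is Lemma 5.1. It shows that on the well-spread part of the spectrum the cost is independent of $M$. Its proof extrapolates a polynomial along a discrete analogue of Föllmer's drift (compare [EL]).

Sections 2–6 already give $\mathrm{BH}_d\le d^{1+o(1)}$. Section 7 handles the part of the spectrum that is not spread by conditioning on a small sample, an idea related to correlation rounding [RT]. Section 8 completes the proofs.

## 2. Notation and tools

We identify functions on the cube with their multi-affine extensions. We write $\partial_T=\prod_{i\in T}\partial_i$ and $T_\rho h(x)=h(\rho x)$. The part of $h$ of degree at most $b$ is $h^{\le b}$. The *spectrum* of $h$ is $\{S:\hat h(S)\ne0\}$. Function norms refer to the uniform probability measure.

Fix $f:\{\pm1\}^n\to[-1,1]$ of degree at most $d$. By Blei's theorem we may assume that $d$ is large. All estimates are uniform in $f$ and $n$. We treat two cases together.

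**The general case.** Replace $f$ by $T_\rho f$ with $\rho=1-1/(2d)$. This changes each coefficient by a factor of at most $2$, and afterwards
$$\sum_i|\partial_if(x)|\le\sqrt2\,d^{3/2}\qquad(x\in\{\pm1\}^n).\tag{1}$$
To see this, write $\rho x_i=\cos\theta_i$, where the sign of $\sin\theta_i=\pm\sqrt{1-\rho^2}$ is ours to choose. Then apply Bernstein's inequality to the original function along $t\mapsto(\cos(\theta_i+t))_i$. (Compare [FHKL].)

**The multilinear case.** The variables form $d$ blocks, and each monomial of $f$ contains exactly one variable from each block.

Random subsets and colourings are chosen independently for each variable in the general case, and for each block in the multilinear case. In both cases the elements of a set in the spectrum of $f$ are treated independently.

**Restrictions.** Let $F$ be a function on $\{\pm1\}^V$ and let $R\subset A\subset V$. For $x\in\{\pm1\}^{V\setminus A}$, let $F_{A,x}$ be obtained by fixing the variables outside $A$ to $x$. Put
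$$F^{A,R}(x)=\widehat{F_{A,x}}(R)=\sum_{S\cap A=R}\hat F(S)\,x^{S\setminus A}.$$
Then $\|F^{A,R}\|_\infty\le\|F\|_\infty$.

A *restriction at scale $m\le d$* is $F=f_{V,x}$, where $V$ is random of density $m/d$ and $x$ is uniform. Its expectation is denoted by $\mathbb E_m$. Restricting $F$ further to a random subset of density $\alpha$ gives scale $\alpha m$.

The *mass* of an event concerning $F$, a set $S\subset V$ and possibly further randomness is $\mathbb E\sum_S\hat F(S)^2\mathbf 1_{\rm event}$. By Parseval's identity, the total mass is at most $1$, and the upper tails of $|S|$ are bounded by those of $\mathrm{Bin}(d,m/d)$. We put $m^+=m+m^{3/4}$.

**Codes.** A *code* on $V$ is a function $\nu\ge0$ on the subsets of $V$ with sum at most $1$. Its *length function* is $\ell=-\log\nu$, and $\ell$ carries the same decorations as $\nu$. We use $0\cdot\infty=0$. All minima over codes below exist by compactness.

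On any finite measure space, Hölder's inequality gives, for $r>0$ and $\nu\ge0$,
$$\|h\|_{p_r}^2\le\Big(\int h^2\nu^{-1/r}\Big)\Big(\int\nu\Big)^{1/r},\tag{2}$$
with equality for $\nu=|h|^{p_r}$. In particular, for a family of coefficients $(c_S)$,
$$\|c\|_{p_r}^2=\min_{\nu\text{ a code}}\ \sum_Sc_S^2\,\nu(S)^{-1/r}.\tag{3}$$

**Classical inequalities.** Besides standard concentration inequalities, we use the following.

* *Hypercontractivity* [O, Ch. 9]. For every $h$ and $1<p\le2$, we have $\|h^{\le b}\|_2\le(p-1)^{-b/2}\|h\|_p$. If $\deg h\le b$, then $\|h\|_4\le3^{b/2}\|h\|_2$.
* *Markov and Chebyshev* [BE]. Let $P=\sum_jP_jz^j$ be a real polynomial of degree at most $D$ with $|P|\le1$ on $[-1,1]$. Then $|P_j|\le D^j/j!$ and $|P(\pm2)|\le4^D$.
* *Loomis–Whitney.* If the complements of $A_1,\dots,A_M$ partition $V$ and $\nu_j$ is a code on $A_j$, then $T\mapsto\prod_j\nu_j(T\cap A_j)^{1/(M-1)}$ is a code on $V$.

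## 3. Bounded scales

Put $Y_p(F)=\sum_{i\in V}\|\partial_iF\|_p^p$. The commutator estimate in the next proof is related to the bound on spectral sensitivity in [ABKRT].

**Lemma 3.1.** *For $1<p\le2$ we have $\mathbb E_mY_p^2\le C_p(m+m^2)$. In the general case we also have $\mathbb E_mY_1^2\le2m^2d+m$.*

*Proof.* In the multilinear case, the sum of $|\partial_if|$ over one block is at most $1$. So $Y_p$ is at most the number of free blocks, and the claim follows.

In the general case, Jensen's inequality and $\sum_i\|\partial_if\|_2^2\le d$ give, for $1\le p\le 2$,
$$\mathbb E_mY_p^2\le\mathbb E\Big(\sum_{i\in V}|\partial_if|^p\Big)^2\le\frac{m^2}{d^2}\Big\|\sum_i|\partial_if|^p\Big\|_2^2+m.$$
For $p=1$ use (1). For $p>1$ it remains to show $\|\sum_i|\partial_if|^p\|_2\le C_pd$.

Let $\mathcal Lx^S=|S|x^S$, and let $\mathcal M$ be multiplication by $f$ on $L_2$. The entry $\langle\mathcal Mx^S,x^T\rangle$ vanishes when $\big||S|-|T|\big|>d$. So $e^{it\mathcal L}\mathcal Me^{-it\mathcal L}$ is a trigonometric polynomial in $t$ of degree at most $d$ and norm at most $1$. Bernstein's inequality gives $\|[\mathcal L,\mathcal M]\|\le d$.

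By Duhamel's formula, $\|[\mathcal L,e^{is\mathcal M}]\|\le sd$ for $s>0$. Applying this to the constant function gives $\|\mathcal Le^{isf}\|_2\le sd$. Also, pointwise,
$$\mathrm{Re}\big(e^{-isf}\mathcal Le^{isf}\big)=\sum_l\sin^2(s\,\partial_lf).$$
Take $s=2^j$. The number of $l$ with $2^{-j-1}<|\partial_lf|\le2^{-j}$ then has $L_2$ norm at most $C2^jd$. Multiply by $2^{-jp}$ and sum over $j\ge0$. ∎

**Lemma 3.2.** *In the general case, for $r\ge2$ and $m\le m_0$,*
$$\mathbb E_m\big\|(\hat F(S))_{|S|=r}\big\|_{p_r}^2\le C(r,m_0)\,d.$$

*Proof.* First let $r=2$. For $i\neq j$ put $c_{ij}=\hat F(\{i,j\})$, and let $a_i=(\sum_jc_{ij}^2)^{1/2}\le1$. Hypercontractivity gives $a_i\le C\|\partial_iF\|_{9/8}$.

Call $j$ *large for $i$* if $|c_{ij}|>a_i^{5/4}/d$. There are at most $d^2a_i^{-1/2}$ such $j$, so by Hölder's inequality
$$\sum_i\ \sum_{j\text{ large for }i}|c_{ij}|^{4/3}\le d^{2/3}\sum_ia_i^{7/6}\le Cd^{2/3}Y_{9/8}.$$

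Let $\tilde a_i$ be the Euclidean norm of the rest of row $i$. We claim that
$$\tilde a_i\le C\big(\|\partial_iF\|_1+a_i^{9/8}\big).$$
We may assume $\tilde a_i>a_i^{9/8}$. Normalize the rest of the row to a unit vector $\phi$, so that $\|\phi\|_\infty\le a_i^{1/8}/d$. The polynomial $\Psi(z)=\partial_iF(z\phi)$ has $\Psi'(0)=\tilde a_i$. It is bounded by $1$ for real $|z|\le da_i^{-1/8}$, so its $j$th coefficient is at most $a_i^{j/8}/j!$ in absolute value. For purely imaginary $z$ with $|z|\le1$,
$$|\Psi(z)|=\Big|\mathbb E\,\partial_iF(x)\prod_j(1+z\phi_jx_j)\Big|\le\sqrt e\,\|\partial_iF\|_1.$$
On this segment, the Taylor polynomial of degree $8$ is therefore bounded by $\sqrt e\|\partial_iF\|_1+a_i^{9/8}$. This bounds its linear coefficient up to an absolute constant and proves the claim.

Now apply Littlewood's inequality $\|c\|_{4/3}^2\le(\sum_i\|c_{i\cdot}\|_2)(\sum_j\|c_{\cdot j}\|_2)$ to the entries that are large in neither direction. Altogether,
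$$\|c\|_{4/3}^2\le C\big(dY_{9/8}^{3/2}+Y_1^2+Y_{9/8}^2\big),$$
and Lemma 3.1 settles $r=2$.

For $r\ge3$, colour $V$ uniformly with $r$ colours and let $A_j$ be the complement of colour $j$. Let $\nu_{j,x}$ be optimal in (3) for level $r-1$ of $F_{A_j,x}$. Put $\bar\nu_j=\mathbb E_x\nu_{j,x}$ and
$$\nu(S)=\mathbb E_{\rm col}\prod_j\bar\nu_j(S\cap A_j)^{1/(r-1)}.$$
An $r$-set $S$ receives all colours with probability $r!/r^r$. By convexity and the AM–GM inequality,
$$\nu(S)^{-1/r}\le C_r\,\mathbb E_{\rm col}\sum_j\mathbf 1_{|S\setminus A_j|=1}\,\bar\nu_j(S\cap A_j)^{-1/(r-1)}.$$
For $h=F^{A_j,R}$ with $|R|=r-1$, hypercontractivity and (2) give
$$\|h^{\le1}\|_2^2\,\bar\nu_j(R)^{-1/(r-1)}\le3\,\mathbb E_x\,h(x)^2\nu_{j,x}(R)^{-1/(r-1)}.$$
Summing over $R$ reduces level $r$ at scale $m$ to level $r-1$ at scale $(1-1/r)m$. ∎

## 4. A first family of codes

**Proposition 4.1.** *Let $0<\delta<1$ and $1\le m\le d$. One can assign a code $\nu$ to each restriction $F$ at scale $m$ so that*
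$$\mathbb E_m\sum_{|S|\le m^+}\hat F(S)^2e^{w(S)}\le C_\delta,\qquad\text{where}\quad w(S)=\max_{T\subset S}\frac{\ell(T)-(2+\delta)m\log m}{|T|+\delta m}.$$

*Proof.* Let $\Sigma(m)$ be the least possible value of the left side. Choose an integer $M$ large in terms of $\delta$, and then $m_0$ large in terms of $M$ and $\delta$.

*Scales $m\le m_0$.* Put $s=2/(2+\delta)$ and $p=2/(1+s)\in(1,2)$. Let $b_i^2=\sum_{S\ni i,\,|S|\le2m}\hat F(S)^2$. Hypercontractivity gives $Y:=\sum_ib_i^p\le C_\delta Y_p$.

Take $q_i=b_i^p/Y$ (or $0$ if $Y=0$) and $\nu(T)=e^{-1}\prod_{i\in T}q_i$. For $|S|\le2m$ we have $e^{w(S)}\le e^{1/\delta}(1+\sum_{i\in S}q_i^{-s})$. Since $\sum_ib_i^2q_i^{-s}=Y^{1+s}$, Lemma 3.1 gives $\Sigma(m)\le C_\delta$.

*Scales $m>m_0$.* Put
$$m'=(1-1/M)m,\qquad \Lambda(m)=(2+\delta)m\log m,\qquad \Delta=(2+\delta/2)m/M.$$
By the choice of $M$ and $m_0$,
$$1+\tfrac M{M-1}\big(\Lambda(m')+\Delta\big)\le\Lambda(m).\tag{4}$$
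Colour $V$ uniformly with $M$ colours and let $A_j$ be the complement of colour $j$. Let $\nu_{j,x}$ be the optimal code for $F_{A_j,x}$ at scale $m'$, with associated function $w_{j,x}$. Put $\bar\nu_j=\mathbb E_x\nu_{j,x}$ and
$$\nu(T)=\mathbb E_{\rm col}\prod_j\bar\nu_j(T\cap A_j)^{1/(M-1)},\qquad\bar w_j(R)=\max_{T\subset R}\frac{\bar\ell_j(T)-\Lambda(m')-\Delta}{|T|+\delta m'}.$$

Fix $S$ in the spectrum with $|S|\le m^+$, and let $T$ attain $w(S)$. Put $b=(1+\delta/8)m/M$. Call the colouring *good for $S$* if, for all $j$,
$$|S\cap A_j|\le(m')^+,\qquad|S\setminus A_j|\le b,\qquad|T\cap A_j|\le(1-1/M)|T|+m^{3/4}.$$
By Hoeffding's inequality this has probability at least $1-1/m$. Jensen's inequality gives
$$\ell(T)\le1+\mathbb E\Big[\tfrac1{M-1}\sum_j\bar\ell_j(T\cap A_j)\ \Big|\ \text{good}\Big].$$
By (4), it follows that $w(S)\le\mathbb E[\sum_j\lambda_j\bar w_j(S\cap A_j)\mid\text{good}]$, where
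$$\lambda_j=\frac{|T\cap A_j|+\delta m'}{(M-1)(|T|+\delta m)}.$$
These weights sum to $1$, and for good colourings they are at most $(1+C_\delta m^{-1/4})/M$. By convexity,
$$e^{w(S)}\le(1+C_\delta m^{-1/4})\ \mathbb E_{\rm col}\,\mathbf 1_{\rm good}\,\frac1M\sum_je^{\bar w_j(S\cap A_j)}.\tag{5}$$

Now fix the colouring, $j$, and $R\subset A_j$. Put $h=F^{A_j,R}$. The sets $S$ with $S\cap A_j=R$ for which the colouring is good satisfy $\sum\hat F(S)^2\le\|h^{\le b}\|_2^2$.

Let $T'$ attain $\bar w_j(R)$ and put $r=|T'|+\delta m'$, which is large. Hypercontractivity gives
$$\|h^{\le b}\|_2^2\le\Big(\frac{r+1}{r-1}\Big)^b\|h\|_{p_r}^2\le e^{\Delta/r}\|h\|_{p_r}^2.$$
Applying (2) with the weight $x\mapsto\nu_{j,x}(T')$, we get
$$\|h^{\le b}\|_2^2\,e^{\bar w_j(R)}\le\mathbb E_x\,h(x)^2e^{w_{j,x}(R)}.$$
With (5), this gives $\Sigma(m)\le(1+C_\delta m^{-1/4})\Sigma(m')$. The product of these factors along a geometric sequence is bounded. ∎

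Define the *excess* of $S$ over the rate $\theta$ by
$$X_\nu^\theta(S)=\max_{T\subset S}\big(\ell(T)-\theta|T|\big).$$
It is increasing in $S$ and convex in $\theta$. Let $\mathbf P_m(\theta,\Lambda,\mu)$ be the following statement:

> There are codes for the restrictions at scale $m$ such that the event "$|S|\le m^+$ and $X^\theta_\nu(S)>\Lambda m$" has mass at most $\mu$.

Fix $\varepsilon>0$ and $k\ge1$. Proposition 4.1 with $\delta\le\varepsilon/(k+1)$ and Markov's inequality show that, for large $d$,
$$\mathbf P_m\big(\tau,\ 2\log m+\varepsilon\log d,\ d^\varepsilon e^{-\tau}\big)\qquad(1\le m\le d,\ \ 0\le\tau\le k\log d).\tag{6}$$

**Definition.** A pair $(u,\lambda)\in[0,2]^2$ is *admissible* if, for all $\varepsilon>0$ and $k\ge1$ and all sufficiently large $d$,
$$\mathbf P_m\big(\tau+u\log d,\ (\lambda+\varepsilon)\log d,\ d^\varepsilon e^{-\tau}\big)\qquad(1\le m\le d,\ \ 0\le\tau\le k\log d).$$

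This notion refers to whichever of the two cases is being considered. By (6), the pair $(0,2)$ is admissible in both.

## 5. The spread part of a bounded polynomial

Hypercontractivity loses a factor exponential in the degree $r$. The next lemma replaces $r$ by a parameter $N$ that can be much smaller.

**Lemma 5.1.** *Let $1\le q\le N\le r\le D$ be integers and let $\xi\ge e^{100r/q}$. Let $h$ be real, with $\|h\|_\infty\le1$ and $\deg h\le D$. Let $g=\sum_{S\in\mathcal S}\hat h(S)x^S$, where all sets in $\mathcal S$ have size at most $r$. Suppose that every $N$-element subset of a member of $\mathcal S$ contains a $q$-element set $T$ with*
$$\|\partial_Tg\|_2^2\le(\xi Dr/N^2)^{-2q}.\tag{7}$$
*Then:*

*(a) For every $t\ge3$, we have $\|g\|_2\le4e^{106N/t}\|h\|_{p_t}+\xi^{-q/10}$.*

*(b) For every set $E$ of measure at most $e^{-216N}$, we have $\|g\|_2\le2\|h\mathbf 1_{E^c}\|_2+4e^{-N}\|h\|_2+\xi^{-q/10}$.*

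*Proof.* Put $\gamma=\|g\|_2\le1$, which we may assume is positive. Put $\kappa=\xi(Dr/N^2)^2$.

**Step 1: a decision tree.** Write $g_Q$ for the restriction of $g$ to a subcube $Q$, with norms taken in the uniform probability measure on $Q$. Start from the whole cube. At a node $Q$, compute for each free variable $l$ the bias
$$\phi_l=\mathbb E_Q[x_lg^2]\,/\,\mathbb E_Q[g^2].$$
If some $|\phi_l|\le\kappa^{-1/2}$, query one such variable. Otherwise stop.

The two children satisfy $\|g_{Q_\pm}\|_2=\sqrt{1\pm\phi_l}\,\|g_Q\|_2>0$. Write
$$\sqrt{1\pm\phi_l}=c_l(1\pm s_l),\qquad\text{so that}\quad c_l^2(1+s_l^2)=1,\quad|s_l|\le\kappa^{-1/2}.$$
Let $s(x)$ be the vector with these entries $s_l$ at the variables queried on input $x$, and with zeros elsewhere.

Let $H(x)$ be the set of free variables at the leaf $Q$ containing $x$, and put $G(x)=\|g_Q\|_2$. Then $\|G\|_2=\gamma$. We have $|\phi_l|\le2\|\partial_lg_Q\|_2/\|g_Q\|_2$ and $\sum_l\|\partial_lg_Q\|_2^2\le r\|g_Q\|_2^2$. Hence $|H(x)|\le4\kappa r$.

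On each leaf, split $g$ into its part $g^\flat$ of degree less than $N$ and the remainder $g^\sharp$. Let $\mathcal T$ be the family of $q$-sets satisfying (7). Every monomial of $g^\sharp$ on a leaf contains a member of $\mathcal T$, so
$$\|g^\sharp\|_2^2\le\mathbb E_x\sum_{T\in\mathcal T,\ T\subset H(x)}\partial_Tg(x)^2.$$
By Cauchy–Schwarz, hypercontractivity and $\sum_T\|\partial_Tg\|_2^2\le2^r$,
$$\|g^\sharp\|_2^4\le\frac{(4\kappa r)^q}{q!}\sum_{T\in\mathcal T}9^r\|\partial_Tg\|_2^4\le\kappa^qe^{4r}\,18^r(\kappa\xi)^{-q}\le e^{7r}\xi^{-q}.$$
Thus $\|g^\sharp\|_2\le\xi^{-0.23q}$.

Split $g^\flat=g_1+g_2$, where $g_2=g^\flat\mathbf 1_{G>e^{50N}\gamma}$. On each leaf, $\|g^\flat_Q\|_4\le3^{N/2}\|g_Q\|_2$. Hence
$$\|g_1\|_2\le\gamma,\qquad\|g_1\|_4\le3^{N/2}e^{50N}\gamma.$$
The function $v=3^{-N/2}g_2$ satisfies $\|v_Q\|_4\le\|g_Q\|_2$ on each leaf, and $\|v\|_1\le e^{-50N}\gamma$.

**Step 2: extrapolation.** Put $\eta=N/(8r)$ and fix $0\le\rho\le1-\eta$. Consider
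$$\Psi(z)=\mathbb E_x\,v(x)\,h\big(\rho(x-zs(x))\big).$$
This is a polynomial of degree at most $D$, and $\Psi(0)=\langle T_\rho h,v\rangle$.

For real $|z|\le\eta\sqrt\kappa=D\sqrt\xi/(8N)$, the argument of $h$ has all coordinates in $[-1,1]$, so $|\Psi(z)|\le1$. Let $P$ be the Taylor polynomial of $\Psi$ of degree $N-1$. Markov's coefficient bound and $j!\ge(j/e)^j$ give
$$|\Psi(z)-P(z)|\le\sum_{j\ge N}(33\,\xi^{-1/2})^j\le2(33\,\xi^{-1/2})^N\qquad(|z|\le3/2).\tag{8}$$

Now let $z\in[1/2,3/2]$. For each node $Q$, define a function of $y\in\{\pm1\}^{\text{free variables of }Q}$ by
$$\sigma_Q(y)=\mathbb E_{x\in Q}\,|v(x)|\prod_{l\text{ free in }Q}\big(1+\rho y_l(x_l-zs_l(x))\big).$$
All factors are nonnegative. We claim that $\|\sigma_Q\|_4\le\|g_Q\|_2$.

At a leaf, $\sigma_Q=T_\rho|v_Q|$, so the claim holds. Suppose that $Q$ queries $l$ and that the claim holds at its children. For fixed $y_l$, Minkowski's inequality bounds the $L_4$ norm of $\sigma_Q$ in the other variables by
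$$\|g_Q\|_2\ \mathbb E_{x_l}\,c_l(1+s_lx_l)\big(1+\rho y_l(x_l-zs_l)\big)=\|g_Q\|_2\ c_l\big(1+\rho(1-z)s_ly_l\big).$$
The $L_4$ norm of $1+\alpha y_l$ is at most $\sqrt{1+3\alpha^2}$. Since $3(1-z)^2\le1$ and $c_l\sqrt{1+s_l^2}=1$, the claim follows.

At the root, $\|\sigma\|_4\le\gamma$ and $\|\sigma\|_1=\|v\|_1\le e^{-50N}\gamma$. Interpolation gives $\|\sigma\|_3\le e^{-50N/9}\gamma$. Since $h(x')=\mathbb E_yh(y)\prod_l(1+y_lx'_l)$ for every point $x'$,
$$|\Psi(z)|\le\mathbb E\,|h|\sigma\le e^{-50N/9}\gamma\|h\|_{3/2}\qquad(1/2\le z\le3/2).$$
Combine this with (8), and apply Chebyshev's bound to $P$ on $[1/2,3/2]$. This gives
$$|\langle T_\rho h,v\rangle|=|P(0)|\le4^N\Big(e^{-50N/9}\gamma\|h\|_{3/2}+2(33\,\xi^{-1/2})^N\Big).\tag{9}$$

**Step 3: removing the noise.** Put $\rho_0=1-1/(4r)$ and
$$W=\sum_{j=N}^{2N}\binom{2N}jT_{\rho_0}^{\,j}(I-T_{\rho_0})^{2N-j}.$$
This is a linear combination of operators $T_\rho$ with $\rho\le\rho_0^N\le1-\eta$. The absolute values of its coefficients sum to at most $9^N$.

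On level $i$, the operator $W$ multiplies by $\Pr[\mathrm{Bin}(2N,\rho_0^i)\ge N]\in[0,1]$. This is at least $1/2$ for $i\le r$, because then $\rho_0^i\ge3/4$. Hence
$$\tfrac12\gamma^2\le\langle Wh,g\rangle=\langle h,Wg_1\rangle+\langle Wh,g_2\rangle+\langle Wh,g^\sharp\rangle.$$
By (9), the second term is at most $e^{-N}\gamma\|h\|_{3/2}+\xi^{-0.4N}$. The third is at most $\xi^{-0.23q}$. The two powers of $\xi$ sum to at most $\frac12\xi^{-q/5}$.

Put $b=Wg_1/\gamma$. Solving the quadratic inequality gives
$$\gamma\le2|\langle h,b\rangle|+2e^{-N}\|h\|_{3/2}+\xi^{-q/10},\qquad\|b\|_2\le1,\qquad\|b\|_4\le e^{53N}.$$
For (a), interpolation gives $\|b\|_{2t/(t-1)}\le e^{106N/t}$, and $p_t\ge3/2$. For (b), use $\|b\mathbf 1_E\|_2\le\|b\|_4\Pr(E)^{1/4}\le e^{-N}$. ∎

## 6. From admissible pairs to the inequality

**Proposition 6.1.** *Let $(u,\lambda)$ be admissible. Then $\|\hat f\|_{p_d}^2\le d^{\max(1,\,u+\lambda)+o(1)}$ in the general case, and $\|\hat f\|_{p_d}^2\le d^{u+\lambda+o(1)}$ in the multilinear case.*

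With $(u,\lambda)=(0,2)$, this already proves $\mathrm{BH}_d\le d^{1+o(1)}$.

*Proof.* Fix $0<\varepsilon<1/4$ and an integer $M\ge\max(200,2/\varepsilon)$. Let $m_0$ be large in terms of both. Constants $C$ may depend on $\varepsilon$ and $M$.

At scale $m$, put $m^-=(1-\varepsilon)m-m^{3/4}$. Let $\langle S\rangle=|S|$ if $|S|\ge m^-$, and $\langle S\rangle=m$ otherwise. Define
$$\mathcal B_m=\mathbb E_m\min_\nu\sum_{|S|\le m^+}\hat F(S)^2\,\nu(S)^{-1/\langle S\rangle}.$$
By (3), $\|\hat f\|_{p_d}^2\le\mathcal B_d$.

For $m_0/M\le m\le m_0$, use the average of one code for each level. In the general case this gives $\mathcal B_m\le Cd$: levels $r\ge2$ are covered by Lemma 3.2, and level $1$ contributes at most $CY_{4/3}^{3/2}$. In the multilinear case, only restrictions of degree at most $2m_0$ contribute, so $\mathcal B_m\le C$ by Blei's theorem.

We will show that, with an **absolute** constant $C_0$,
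$$\mathcal B_m\le C_0\,\mathcal B_{m/M}+Cd^{\,u+\lambda+O(\varepsilon)}\qquad(m>m_0).\tag{10}$$
Iterating (10) costs a factor $O(d^{\log C_0/\log M})$. Taking $\varepsilon$ small and $M$ large then proves the proposition.

Put $a=m/M$, $N=\lceil300a\rceil$ and $k=40M$. Let $\nu^0$ and $w$ come from Proposition 4.1 with $\delta=1/M$. Then
$$\ell^0(T)\le w(S)(|T|+a)+3m\log d\qquad(T\subset S).\tag{11}$$
Put $\pi(T)=\sum_{S\supset T,\,|S|\le2m}\hat F(S)^2$, so that $\sum_T\pi(T)\le4^m$.

We split the spectral sets with $|S|\le m^+$ into three classes. We use four codes in all, and averaging them costs a factor of at most $4$.

**Class 1: $w(S)\le k\log d$.** By (11), $\nu^0(S)^{-1/\langle S\rangle}\le d^{3k}$.

For each integer $0\le\tau\le3k\log d$, take the codes supplied by admissibility, and let $\nu^1$ be their average. Consider the sets for which $\tau$ is the least integer at which the excess bound holds. They have mass at most $d^\varepsilon e^{1-\tau}$. Since $\langle S\rangle\ge\max(|S|,(1-2\varepsilon)m)$, they satisfy
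$$\nu^1(S)^{-1/\langle S\rangle}\le Ce^\tau d^{\,u+\lambda+O(\varepsilon)}.$$
The sets with no such $\tau$ have mass at most $ed^{\varepsilon-3k}$, and for them we use $\nu^0$. So Class 1 contributes at most $Cd^{u+\lambda+O(\varepsilon)}$.

For all other sets, $w(S)\,a\ge40m\log d$.

**Class 2: $w(S)>k\log d$, and either $|S|<m^-$ or some $N$-set $T\subset S$ has $\pi(T)\ge e^{-w(S)N/2}$.** In the first case, (11) gives $\ell^0(S)\le w(S)m$. In the second case, use the code
$$\nu^2(S)=4^{-m}\sum_{T\subset S}\pi(T)\,\nu^0(S\setminus T).$$
By (11),
$$\ell^2(S)\le2m+w(S)\big(|S|-N/2+a\big)+3m\log d\le w(S)|S|.$$
In both cases the weight of $S$ is at most $e^{w(S)}$. By Proposition 4.1, Class 2 contributes at most $C$.

**Class 3: the remaining sets.** Colour $V$ uniformly, with colour classes $A_1,\dots,A_M$. Let $\nu_{j,x}$ be the optimal code for $F_{A_j,x}$ in the definition of $\mathcal B_a$. On subsets of $A_j$ put $\nu_j=\frac12(\nu^0+\mathbb E_x\nu_{j,x})$, and define
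$$\nu^3(S)=\mathbb E_{\rm col}\prod_j\nu_j(S\cap A_j),\qquad K_R=\nu_j(R)^{-1/|R|}\quad(R\subset A_j).$$
If $m^-\le|S|\le m^+$, then with probability at least $1/2$ all the sizes $|S\cap A_j|$ lie in $[a^-,a^+]\subset[a/2,2a]$. Convexity and the weighted AM–GM inequality give
$$\nu^3(S)^{-1/|S|}\le\frac{16}M\,\mathbb E_{\rm col}\sum_j\mathbf 1_{a^-\le|S\cap A_j|\le a^+}\,K_{S\cap A_j}.\tag{12}$$

Fix the colouring, $j$, and $R\subset A_j$ with $a^-\le|R|\le a^+$. Let $h=F^{A_j,R}$. Let $g$ be the part of $h$ that comes from Class 3 sets $S$ with $S\cap A_j=R$, and assume there is such a set. Let $\omega$ be the least $w(S)$ among them. By (11),
$$\ell^0(R)\le4\omega|R|\le8\omega a,\qquad\text{and so}\quad K_R\le2e^{4\omega}.$$

Every $N$-subset $T$ of a set in the spectrum of $g$ satisfies $\|\partial_Tg\|_2^2\le\pi(T)\le e^{-\omega N/2}$. Since $\omega>40M\log d$, Lemma 5.1 applies with
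$$q=N,\qquad r=\lfloor2m\rfloor,\qquad D=2d,\qquad\xi=e^{\omega/5}.$$
Use part (a) with $t=|R|$, noting that $N/t\le602$, and then use (2). With an absolute constant $C'$,
$$\|g\|_2^2\,K_R\le C'\,\mathbb E_x\,h(x)^2\nu_{j,x}(R)^{-1/|R|}+4e^{4\omega-\omega N/25}.$$
The last term is at most $4e^{-8\omega a}\le4\nu^0(R)$, so it sums to at most $4$ over $R$.

By (12), Class 3 contributes at most $16(C'\mathcal B_a+4)$. This proves (10). ∎

## 7. Propagating a bound on the excess

The excess in (6) grows with the scale. We now show that this growth essentially stops once the rate is large enough for Lemma 5.1 to apply.

**Proposition 7.1.** *Let $0<\varepsilon<1$ and $k\ge1$, and let $d$ be large in terms of these. Let $d^\varepsilon\le m_1\le d$, $\Lambda\ge0$, $\mu\ge d^{-k}$ and $\theta\le k\log d$. Assume that*
$$e^\theta\ge d^\varepsilon(d/m_1)^2\ \ \text{(general case)},\qquad e^\theta\ge d^\varepsilon\ \ \text{(multilinear case)}.$$
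*If $\mathbf P_m(\theta,\Lambda,\mu)$ holds for all $1\le m\le m_1$, then $\mathbf P_m(\theta,\Lambda+\varepsilon\log d,d^\varepsilon\mu)$ holds for all $1\le m\le d$.*

The idea is to use a small sample of $S$ to predict a set $J$ of variables that can be encoded cheaply. Either $S\setminus J$ is spread, and Lemma 5.1 applies, or a bounded potential changes by enough to pay for ordinary hypercontractivity.

*Proof.* Put
$$L=\log d,\qquad\beta=\varepsilon/(50k),\qquad\kappa=e^\theta d^{-\varepsilon/4},\qquad\kappa_1=e^\theta d^{-\varepsilon/2}.$$
We will choose a constant $C_1$ and then an integer $M$, both depending only on $\varepsilon$ and $k$. Constants implied by $O(\cdot)$ do not depend on $C_1$ or $M$. We take $d$ large in terms of all these constants.

A quantity is *negligible* if it is at most $d^{-3k+o(1)}$. All scales below are at least a constant times $d^\varepsilon$, so at each of them the event $|S|>m^+$ has negligible mass. We omit $\theta$ from the notation for excess.

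### Step 0: three facts

Given $F$, let $\mathbf S$ be the random set with $\Pr(\mathbf S=S)=\hat F(S)^2$ for $S\ne\emptyset$. Put
$$\pi(T)=\Pr(T\subset\mathbf S),\qquad Z(R)=Z_F(R)=\mathbb E(1+\kappa)^{|R\cap\mathbf S|}=\sum_{T\subset R}\kappa^{|T|}\pi(T).$$
Then $Z\ge1$, and adding one element to $R$ changes $\log Z(R)$ by at most $\log(1+\kappa)=O(L)$. For $T\ne\emptyset$ we have $\pi(T)=\|\partial_TF\|_2^2$. Hence
$$\mathbb E_xZ_{F_{A,x}}(R)=Z_F(R)\qquad(R\subset A).\tag{13}$$

Let $m\ge m_1$. Since $\mathbb E_m\sum_T\pi(T)\le e^m$, we may discard a negligible set of restrictions and assume
$$\sum_T\pi(T)=\mathbb E\,2^{|\mathbf S|}\le e^{2m}.$$
We may likewise assume $\deg F\le D$, where $D=2d$ in the general case and $D=\lfloor2m\rfloor$ in the multilinear case.

**(F1)** *Suppose the Fourier expansion of $F$ is partitioned into pieces $x^Rh_R$, where $h_R$ does not involve the variables in $R$. If each set $E_R$ has measure at most $e^{-20m}$, then $\sum_R\|h_R\mathbf 1_{E_R}\|_2^2$ is negligible.*

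Indeed, Cauchy–Schwarz and hypercontractivity give
$$\|h_R\mathbf 1_{E_R}\|_2^2\le2\cdot3^{6m}e^{-10m}\|h_R\|_2^2+2\|h_R-h_R^{\le6m}\|_2^2,$$
and $\Pr(|\mathbf S|>6m)\le e^{-2m}$.

**(F2)** *Let $A\subset V$ be random of fixed density $\alpha\in(0,1]$. There is a code $\nu_A$, depending on $F$ and $A$, such that $\ell_A(S\cap A)\le12k\alpha mL$ outside negligible mass.*

Indeed, Proposition 4.1 with $\delta=1/2$ gives codes $\nu_x$ for $F_{A,x}$ with $\ell_x(R)\le11k\alpha mL$ outside negligible mass. Take $\nu_A=\mathbb E_x\nu_x$, and apply (F1) with $E_R=\{x:\nu_x(R)>e^{20m}\nu_A(R)\}$.

**(F3)** *For any code $\nu'$ chosen independently of $S$, outside mass $e^{-m}$ every $T\subset S$ satisfies $\pi(T)\ge e^{-m}\nu'(T)$.*

This is a union bound over the sets $T$ that violate the inequality.

### Step 1: the recursion

Let $U\subset V$ be random of density $\beta$. A *strategy* assigns to each triple $(F,U,S\cap U)$ a code $\nu$ on $V\setminus U$. Put $\Gamma=20M^2$ and $\Theta(s)=\min(\max(s,0),L^2)$. Define
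$$\mathrm{sc}(S)=\frac{X_\nu(S\setminus U)}m-\frac\Gamma{Lm}\log Z(S\cap U),\qquad\mathcal V_m(\Lambda')=\min_{\rm strategies}\mathbb E\sum_S\hat F(S)^2\,\Theta\big(\mathrm{sc}(S)-\Lambda'\big).$$
We claim that there is $C_2$, **independent of $M$**, such that
$$\mathcal V_m(\Lambda'+C_2)\le13\,\mathcal V_{m/M}(\Lambda')+d^{-2k}\qquad(m\ge m_1,\ \Lambda'\ge0).\tag{14}$$

Steps 2–5 prove (14). Put
$$a=m/M,\qquad q=\lceil C_1a\rceil,\qquad N=\lceil4q/\beta\rceil,\qquad C_2=24+1080\,C_1/\beta.$$
Then $C_2\ge24+216N/a$. We take $M$ large enough that $N\le m$.

Partition $U$ uniformly at random into $U_0,\dots,U_{M-1}$, and $V\setminus U$ into $A_1,\dots,A_M$. The set $V_j=U_0\cup A_j$ has density $1/M$, and $U_0$ has relative density $\beta$ in it. So $(F_{V_j,x},U_0)$ has the distribution used to define $\mathcal V_a$. We also choose an independent uniformly random order on $V$.

### Step 2: the set $J$ and the potential

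List $P=S\cap U_0$ in the chosen order as $i_1,\dots,i_t$. For $0\le s<t$, let $\varphi_s(l)$ be the probability that $l\in\mathbf S$ when the law of $\mathbf S$ is reweighted by $(1+\kappa)^{|\{i_1,\dots,i_s\}\cap\mathbf S|}$. Then
$$\log Z(P)=\sum_{s<t}\log\big(1+\kappa\varphi_s(i_{s+1})\big).\tag{15}$$
Let $\varphi=\varphi^P$ be the average of the $\varphi_s$. If $t=0$ or $t>2m$, put $\varphi=0$ instead. By Jensen's inequality,
$$\sum_l\varphi(l)\le\log_2\big((1+\kappa)^{2m}e^{2m}\big)\le mL^2.$$
Define
$$J=\{l\in V\setminus U_0:\ \kappa\varphi(l)\ge1\}.$$
Then $|J|\le e^\theta m$, and $J$ depends on $S$ only through $P$.

Call a $q$-set $T$ *heavy* if $\pi(T)\ge\kappa_1^{-q}$. Call $S$ *clustered* if $S\setminus(U_0\cup J)$ contains an $N$-set all of whose $q$-subsets are heavy. We show that, outside negligible mass,
$$\log Z(S\cap U)\ge M\log Z(P)-3Mm,\tag{16}$$
$$\log Z(S\cap U)\ge M\log Z(P)+aL\qquad\text{if $S$ is clustered}.\tag{17}$$
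We may assume $|S|\le2m$.

*Proof of (16).* Apply (F3) to $\nu'(T)=e^{-2Mm}\prod_c\pi(T\cap U_c)$, for $T\subset U$. This gives
$$Z(S\cap U)\ge e^{-m-2Mm}\prod_cZ(S\cap U_c).$$
For fixed $S$, the variables $\log Z(S\cap U_c)$ have the same mean. By McDiarmid's inequality they are all within $m^{2/3}$ of it, except with negligible probability. This proves (16).

*Proof of (17).* Put $G(R)=\sum_{l\in R}\log(1+\kappa\varphi(l))$. Each term is $O(L)$. Fix $S$ with $a\le|S|\le2m$; smaller sets cannot be clustered. Each probabilistic assertion below fails with negligible probability.

First, $|t-\beta|S|/M|\le m^{2/3}$. Given $t$, the sequence $i_1,\dots,i_t$ is a uniform sample from $S$ without replacement. Azuma's inequality applied to (15), followed by concavity of the logarithm, gives
$$\log Z(P)\le\frac t{|S|-t}\,G(S)+m^{2/3}.$$
Hence $M\log Z(P)\le\beta G(S)+O(aL)$.

Next condition on $U_0$ and the order. This determines $\varphi$, $J$, and whether $S$ is clustered. If it is, fix an $N$-set witnessing this. The elements of $S\setminus U_0$ now lie in $U$ independently, each with probability at least $\beta(1-1/M)$. By Hoeffding's inequality,
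$$G\big((S\cap U)\setminus U_0\big)\ge\beta G(S)-O(aL)\ge M\log Z(P)-O(aL).\tag{18}$$
By the same inequality, $U$ contains at least $q$ elements of the witness. So there is a heavy set $T_0\subset(S\cap U)\setminus J$.

Apply (F3) to the code
$$\nu'(T)=\sum_{P'\subset U_0}\ \sum_{T'\cup T''=T}\nu_{U_0}(P')\cdot e^{-m}\prod_{l\in T'}\frac{\varphi^{P'}(l)}{L^2}\cdot e^{-2m}\pi(T'').$$
Keep only the term with $P'=P$, $T'=S\cap U\cap J$ and $T''=T_0$. By (F2), $\ell_{U_0}(P)=O(aL)$. Also $m\log L=o(aL)$. Therefore
$$\log Z(S\cap U)\ge\log\big(\kappa^{|T'|+q}\,\pi(T'\cup T_0)\big)\ge\sum_{l\in T'}\log(\kappa\varphi(l))+q\log\frac\kappa{\kappa_1}-O(aL).$$
By the definition of $J$, the sum is at least $G((S\cap U)\setminus U_0)-2m$. With (18), we obtain
$$\log Z(S\cap U)\ge M\log Z(P)+\tfrac14\varepsilon C_1aL-O(aL).$$
Choose $C_1\ge400k/\varepsilon$ so large that (17) follows.

Call $S$ *typical* if $|S|\le2m$, if (16) and (17) hold, and if the bound in (F2) holds for $A=V,V_1,\dots,V_M$. Since $\Theta\le L^2$, atypical sets make a negligible contribution to (14).

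### Step 3: the strategy at scale $m$

Take an optimal strategy for $\mathcal V_a(\Lambda')$. Let $\nu_{j,x}$ be the code on $A_j$ that it assigns to $(F_{V_j,x},U_0,P)$. Let $\nu_j$ be its average over $x$. For $y\in\{\pm1\}^J$, let $\nu_{j,y}$ be its average over those $x$ that agree with $y$ on $J\setminus A_j$. Put
$$\nu^J(T)=\mathbb E_y\prod_j\nu_{j,y}(T\cap A_j).$$
Denote the corresponding excesses by $X_{j,x}$, $X_j$, $X_{j,y}$ and $X^J$.

At scale $m$ we use the average of the following three codes on $V\setminus U$:
$$\prod_j\nu_j(T\cap A_j),\qquad e^{-m-\theta|T\cap J|}\,\nu^J(T\setminus J),\qquad\sum_{S'\supset T}2^{-|S'|}\nu_V(S').$$
The second is a code because $(1+e^{-\theta})^{|J|}\le e^m$. These codes depend on the auxiliary partitions and the order. This is harmless, since for each $(F,U)$ we can fix the best choice.

The third code gives $\mathrm{sc}(S)\le O(L)\le L^2/M$ for typical $S$. Consequently, for typical $S$ and any real $s_1,\dots,s_M$,
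$$\mathrm{sc}(S)-\Lambda'-C_2\le\frac1M\sum_js_j\quad\Longrightarrow\quad\Theta\big(\mathrm{sc}(S)-\Lambda'-C_2\big)\le\frac1M\sum_j\Theta(s_j).\tag{19}$$
This follows from convexity if all $s_j\le L^2$, and it is immediate otherwise.

Put $z=z(P)=\frac\Gamma{La}\log Z(P)+\Lambda'+1$, and define
$$W_j=\mathbb E\sum_{P\subset U_0}\ \sum_{R\subset A_j}\mathbb E_x\,F^{V_j,P\cup R}(x)^2\ \Theta\big(X_{j,x}(R)/a-z\big).$$
By (13), Markov's inequality and (F1), we have $\log Z_{F_{V_j,x}}(P)\le\log Z(P)+20m$ outside negligible mass. Since $20m\Gamma/(La)\le1$,
$$W_j\le\mathcal V_a(\Lambda')+\text{negligible}.\tag{20}$$

### Step 4: clustered sets

Let $S$ be typical and clustered. The first code and (17) give the hypothesis of (19) with
$$s_j=X_j(S\cap A_j)/a-20M-z.$$
Fix $P$ and $R\subset A_j$. Apply Markov's inequality to $\nu_{j,x}(T)$, where $T$ attains $X_j(R)$. This gives $X_j(R)\le X_{j,x}(R)+20m$ outside a set of $x$ of measure $e^{-20m}$.

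By (F1), clustered sets contribute at most $\frac1M\sum_jW_j$, plus a negligible amount.

### Step 5: the other sets

Fix $P$, and hence $J$. For $Q\subset V\setminus(U_0\cup J)$, put $c_Q(y)=F^{V\setminus J,\,P\cup Q}(y)$. Then $\mathbb E_yc_Q(y)^2$ is the sum of $\hat F(S)^2$ over the sets with $S\setminus J=P\cup Q$. Call $Q$ *relevant* if one of these sets is typical and not clustered.

For such a set $S$, the second code and (16) give
$$\mathrm{sc}(S)-\Lambda'\le X^J(Q\setminus U)/m-z+3.$$
Put $\pi_y(T)=\|\partial_TF_{V\setminus J,y}\|_2^2$, whose mean is $\pi(T)$ for $T\neq\emptyset$. For relevant $Q$, Markov's inequality and a union bound show that, outside a set of $y$ of measure $e^{-20m}$,
$$X^J(Q\setminus U)\le\sum_jX_{j,y}(Q\cap A_j)+21m,\qquad\pi_y(T)\le e^{23m}\pi(T)\quad(\emptyset\ne T\subset Q).\tag{21}$$
By (F1), the exceptional pairs $(Q,y)$ contribute negligibly. By (19), what remains is at most the average over $j$ of
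$$\mathbb E\sum_P\mathbb E_y\sum_{\substack{Q\text{ relevant}\\ \text{(21) holds}}}c_Q(y)^2\ \Theta\Big(\frac{X_{j,y}(Q\cap A_j)-216N}a-z\Big).\tag{22}$$

Fix $j$, $P$, $y$ and $Q'\subset A_j\setminus J$. For $x'\in\{\pm1\}^{V\setminus(V_j\cup J)}$, put
$$h(x')=\sum_{Q\cap A_j=Q'}c_Q(y)\,(x')^{Q\setminus A_j}=F^{V_j\setminus J,\,P\cup Q'}(y,x').$$
Then $\|h\|_\infty\le1$ and $\deg h\le D$. Let $g$ be the part of this sum over the relevant $Q$ that satisfy (21).

Every $N$-subset of such a $Q$ contains a $q$-set $T$ that is not heavy. When $T\subset Q\setminus A_j$, it satisfies
$$\|\partial_Tg\|_2^2\le\pi_y(T)\le e^{23m}\kappa_1^{-q}.$$
Take $r=\lfloor2m\rfloor$ and $\xi=d^{\varepsilon/5}$. We have $Dr/N^2\le4M^2d/m_1$ in the general case and $Dr/N^2\le4M^2$ in the multilinear case. So the hypothesis on $\theta$ implies (7) for large $d$.

Write $x=(y|_{J\setminus A_j},x')$. By Markov's inequality, $X_{j,y}(Q')\le X_{j,x}(Q')+216N$ outside a set $E$ of $x'$ of measure at most $e^{-216N}$. Lemma 5.1(b) gives
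$$\|g\|_2^2\ \Theta\Big(\frac{X_{j,y}(Q')-216N}a-z\Big)\le12\,\mathbb E_{x'}h(x')^2\,\Theta\Big(\frac{X_{j,x}(Q')}a-z\Big)+L^2\big(48e^{-2N}\|h\|_2^2+3d^{-\varepsilon q/25}\big).$$

Sum this over the pairs $(P,Q')$ that come from typical sets, and average over $y$. Each such pair is determined by $S\cap V_j$, so by (F2) there are at most $d^{12ka}$ of them. Since $\varepsilon q/25\ge16ka$, the error terms are negligible.

In the main term, the factor $\Theta$ does not involve $y|_{J\cap A_j}$. Averaging $h(x')^2$ over those variables gives, by Parseval's identity,
$$\sum_{R\subset A_j,\ R\setminus J=Q'}F^{V_j,P\cup R}(x)^2.$$
For each such $R$ we have $X_{j,x}(Q')\le X_{j,x}(R)$. So (22) is at most $12W_j$, plus a negligible amount. Together with Step 4 and (20), this proves (14).

### Step 6: iteration

Choose $M$ so large that also $C_2/\log M\le\varepsilon/4$. Given $m>m_1$, let $i$ be the least integer with $m/M^i\le m_1$. Then $i\le L/\log M$.

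The hypothesis and $Z\ge1$ give $\mathcal V_{m/M^i}(\Lambda)\le2L^2\mu$. By (14),
$$\mathcal V_m(\Lambda+\varepsilon L/4)\le3\cdot13^iL^2\mu\le d^{\varepsilon/2}\mu.$$
For $|S|\le2m$, the potential term in the score is $O(\Gamma)$. So an optimal strategy $\nu^{U,P}$, now indexed by $P=S\cap U$, has excess at most $(\Lambda+\varepsilon L/2)m$ on $S\setminus U$, outside mass $2d^{\varepsilon/2}\mu$.

Finally, define a code on $V$ by
$$\nu(T)=\sum_{T\cap U\subset P\subset U}2^{-|P|}\,\nu_U(P)\,\nu^{U,P}(T\setminus U).$$
By (F2), outside negligible mass this increases the excess by at most $12k\beta mL+2m\le\varepsilon mL/2$. Fixing the best $U$ for each $F$ proves the proposition. ∎

## 8. Proofs of the theorems

**Proof of Theorem B.** Restrict the form to sign vectors and treat its real and imaginary parts separately. This puts us in the multilinear case.

Let $0<u\le2$, and let $0<\varepsilon<\min(u,1)$. For $m\le m_1=d^\varepsilon$, (6) implies
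$$\mathbf P_m\big(\tau+u\log d,\ 3\varepsilon\log d,\ d^\varepsilon e^{-\tau}\big).$$
Proposition 7.1, with $k+2$ in place of $k$, extends this to all $m\le d$, with $4\varepsilon\log d$ and $d^{2\varepsilon}e^{-\tau}$ in the last two places. Hence $(u,0)$ is admissible for every such $u$. Proposition 6.1 completes the proof. ∎

**Proof of Theorem A.** In the general case, the same argument shows that $(2,0)$ is admissible.

Suppose that $(u',\lambda')$ is admissible and $0<u<u'$. We claim that $(u,\lambda)$ is admissible, where
$$\lambda=\Big(1-\frac u{u'}\Big)(2-u)+\frac u{u'}\,\lambda'.$$

Let $\varepsilon<u/2$ and $m_1=d^{1-u/2+\varepsilon}$. For $m\le m_1$, average the code from (6) with the code supplied by $(u',\lambda')$. The excess is convex in the rate, so
$$X^{\tau+u\log d}\le\Big(1-\frac u{u'}\Big)X^\tau+\frac u{u'}\,X^{\tau+u'\log d}.$$
Since $2\log m\le(2-u+2\varepsilon)\log d$, we obtain
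$$\mathbf P_m\big(\tau+u\log d,\ (\lambda+4\varepsilon)\log d,\ 2d^\varepsilon e^{-\tau}\big)\qquad(1\le m\le m_1).$$
Also $d^u\ge d^\varepsilon(d/m_1)^2$, so Proposition 7.1 applies. As $\varepsilon$ is arbitrary, the claim follows.

Put $y=(2-u-\lambda)/u$, and define $y'$ in the same way from $(u',\lambda')$. The recursion becomes
$$y=y'+1-u/u'.$$
Fix an integer $j\ge2$. Start from $(2,0)$, where $y=0$, and take $j$ steps with $u/u'=1-1/j$. We reach an admissible pair with $y=1$ and $u=2(1-1/j)^j$. For this pair,
$$u+\lambda=2-2(1-1/j)^j.$$
As $j\to\infty$, this tends to $2-2/e>1$. Proposition 6.1 now gives $\|\hat f\|_{p_d}^2\le d^{\,2-2/e+o(1)}$, which is Theorem A. ∎
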